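\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\aA}{{\mathcal A}}
\newcommand{\BB}{{\mathfrak B}}
\newcommand{\DD}{{\mathfrak D}}
\newcommand{\GG}{{\mathfrak G}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\II}{{\mathcal I}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\sS}{{\mathcal S}}
\newcommand{\UU}{{\mathcal U}}
\newcommand{\VV}{{\mathcal V}}
\newcommand{\La}{\Lambda}
\newcommand{\de}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\loc}{{\rm loc}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
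\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Ergodic hypothesis and approach to equilibrium for generic quantum spin systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small\textbf{Abstract.} We prove the Boltzmann ergodic hypothesis for a Baire generic, absolutely summable, translation-invariant interaction of quantum spins on $\Z^d$: every state invariant under space and time translations is a mixture of equilibrium states. We then show that, for any given ergodic initial state and a generic interaction, the time averages converge along a subsequence to an equilibrium state of the same energy. No noise, reservoir or mixing assumption is used.}

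\tableofcontents

\section{Introduction}

Place a copy of $\C^q$, $q\ge2$, at each site of $\Z^d$, $d\ge1$. The observables of this system evolve according to the Heisenberg equation
\begin{equation}\label{E:heis}
\dot A=\de_\Phi(A):=i\sum_X[\Phi(X),A].
\end{equation}
Here $X$ runs over the nonempty finite subsets of $\Z^d$, and the interaction $\Phi$ is a translation-invariant family of self-adjoint operators $\Phi(X)$ acting on the spins in $X$. We let $\Phi$ vary in the separable Banach space $\BB$ with norm
\begin{equation}\label{E:norm}
\|\Phi\|=\sum_{X\ni0}w(X)\|\Phi(X)\|,
\end{equation}
where $w\ge1$ is any fixed translation-invariant weight equal to $1$ on cubes. The choice $w=1$ gives the usual space of absolutely summable interactions. For $d=1$, the choice $w(X)=(1+\diam X)/|X|$ gives the classical space of chains with bounded surface energy, in which the dynamics always exists and there is one KMS state at each temperature \cite{A,BR}.

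The ergodic hypothesis asserts that, for a typical infinite Hamiltonian system, the only translation-invariant stationary states are mixtures of equilibrium states. It is the main unproved input in the derivation of hydrodynamics from mechanics \cite{Sp}. Gurevich and Suhov \cite{GS} verified it for classical particles, but only among states assumed in advance to be Gibbsian for a suitable potential. Olla, Varadhan and Yau \cite{OVY} and Fritz, Funaki and Lebowitz \cite{FFL} obtained it after adding noise to the dynamics. In the quantum work of Nachtergaele and Yau \cite{NY} it is an assumption. The result closest to ours is due to Haag, Kastler and Trych-Pohlmeyer \cite{HKT}, who derived the KMS condition from stability under local perturbations. They need time-integrable commutators, a property that is known essentially only for free systems.

A companion question, which goes back to Ruelle \cite{R}, is whether a translation-invariant state gains entropy and reaches equilibrium as $t\to\infty$. Jak\v si\'c, Pillet and Tauber \cite{JPT} formulated it for \eqref{E:heis} and proved structural results. Thermalization theorems for large finite systems, such as \cite{MAMW,PC}, take the time average before the thermodynamic limit, and impose conditions on the spectral gaps and on the initial ensemble. Non-thermal stationary states do occur in special non-integrable models \cite{SM}.

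We show that the ergodic hypothesis holds for a residual set of $\Phi\in\BB$, in every dimension and with no restriction on the stationary state (Theorem \ref{T:erg}). We know of no earlier proof of this property for even one translation-invariant spin Hamiltonian. It follows that all eigenvectors of the corresponding large periodic systems are, on spatial average, locally mixtures of equilibrium states (Corollary \ref{C:eig}). We also answer the second question for generic $\Phi$, along a subsequence of times (Theorem \ref{T:app}).

The scheme of the proofs comes from Nersesyan's work \cite{N} on the bilinear Schr\"odinger equation. There one takes an extremal element of a weakly compact limit set and shows that, unless it is the desired state, a small control strictly improves a Lyapunov function. We apply this to an extreme stationary state, and to a minimizer on the weak $\om$-limit set of the time averages. Since \eqref{E:heis} is autonomous, the control has to be a small \emph{time-independent} change of $\Phi$. The improvement it produces does not vanish with its size. This is impossible at a continuity point of a suitable semicontinuous function of $\Phi$, and such points are generic (cf.\ \cite{F}).

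Most of the work lies in constructing the control. In a large cube, a non-equilibrium state occupies an exponentially small part of its energy shell. We embed this part at random into a part of higher entropy, and average the embedding along the dynamics to make it almost conserved. Its translates have almost orthogonal ranges, so the resulting interaction is small in $\BB$ and yet acts on a time scale independent of the size of the cube. The use of random perturbations to produce thermal behaviour goes back to Deutsch \cite{D}, and typical subspaces of spin systems are studied in \cite{BKSS}.

The results concern generic elements of $\BB$. They say nothing about a prescribed finite-range model, and the proof does not cover weights that grow on cubes.

\bigskip\noindent\textbf{Notation}

\medskip\noindent
For finite $X\subset\Z^d$, let $\HH_X=(\C^q)^{\otimes X}$, let $\aA_X$ be the algebra of operators on $\HH_X$, and let $X^r$ be the $r$-neighborhood of $X$ in the maximum norm $|\cdot|$. The union of the $\aA_X$ is $\aA_\loc$, its completion is $\aA$, and $\theta_x$ is the translation by $x$. The set $\II$ of translation-invariant states is convex, and is compact and metrizable in the weak-$*$ topology. Its extreme points are called ergodic. We put
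$$
H_\La=\sum_{X\subset\La}\Phi(X),\qquad h_\Phi=\sum_{X\ni0}\frac{\Phi(X)}{|X|},\qquad E_\Phi(\psi)=\psi(h_\Phi),
$$
and write $s(\psi)$ for the mean entropy of $\psi\in\II$. Given a density matrix $\si$ on $\HH_{[1,L]^d}$, we call the translates of $[1,L]^d$ by $L\Z^d$ \emph{cells}. The product of copies of $\si$ over all cells is $\si^\infty$, and $\bar\si\in\II$ is its average over translations.

\section{Preliminaries}

We use the following standard facts \cite{BR,I}. For cubes $\La$, one has $\|H_\La\|\le|\La|\|\Phi\|$ and $\|H_\La-\sum_{x\in\La}\theta_xh_\Phi\|=o(|\La|)$. The function $s:\II\to[0,\log q]$ is affine and upper semicontinuous, and the restriction of $\psi$ to $\La$ has entropy at least $|\La|s(\psi)$. For local $A$, the map $\Phi\mapsto\de_\Phi(A)$ is continuous. Finite-range interactions are dense in $\BB$.

Let $\DD$ be the set of $\Phi$ for which both spaces $(1\pm\de_\Phi)\aA_\loc$ are dense in $\aA$.

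\begin{lemma}\label{L:dyn}
The set $\DD$ is a dense $G_\de$ containing all finite-range interactions. For $\Phi\in\DD$, the closure of $\de_\Phi$ generates a group of automorphisms $\tau_t=\tau_t^\Phi$, and
$$
\tau_t(A)=\lim_{\La\to\Z^d}e^{itH_\La}Ae^{-itH_\La},\qquad A\in\aA.
$$
The map $\Phi\mapsto\tau_t^\Phi(A)$ is continuous on $\DD$. Both statements hold locally uniformly in $t$.
\end{lemma}
\begin{proof}
The distance from a given $A$ to $(1\pm\de_\Phi)\aA_\loc$ is upper semicontinuous in $\Phi$, so $\DD$ is a $G_\de$. It contains the finite-range interactions by \cite[Theorem 6.2.4]{BR}. As limits of inner derivations, $\pm\de_\Phi$ are dissipative. The rest follows from the Lumer--Phillips and Trotter--Kato theorems.
\end{proof}

Since $H_\La$ is conserved by its own dynamics, the lemma gives $E_\Phi(\psi\circ\tau_t)=E_\Phi(\psi)$ for $\psi\in\II$. The set of stationary states is
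$$
\sS(\Phi)=\{\psi\in\II:\ \psi(\de_\Phi A)=0\text{ for all }A\in\aA_\loc\}.
$$
It is compact and convex, and contains the tracial state. For $\Phi\in\DD$, it consists of the $\tau$-invariant elements of $\II$.

For $\beta\in\R$, let $\EE_\beta$ be the set of maximizers of $s-\beta E_\Phi$ on $\II$, and let $\EE_{\pm\infty}$ be the set of minimizers of $\pm E_\Phi$. The elements of these sets are the \emph{equilibrium states}. They are stationary. Indeed, $\EE_0$ consists of the tracial state. If $\beta\ne0$ and $A=A^*\in\aA_{[1,L]^d}$, conjugate $\psi\in\EE_\beta$ by a copy of $e^{i\e A}$ in every cell and average over translations. The entropy is unchanged, so the derivative of the energy at $\e=0$, which is $L^{-d}\psi(\de_\Phi A)$ up to sign, must vanish.

The function $S(E)=\max\{s(\psi):E_\Phi(\psi)=E\}$ is concave on the interval $E_\Phi(\II)$, so it has a supporting line at each interior point. Hence, if $\om\in\II$ is not an equilibrium state, then
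\begin{equation}\label{E:gap}
E=E_\Phi(\om)\text{ is interior to }E_\Phi(\II)\quad\text{and}\quad s(\om)<S(E).
\end{equation}

The next two lemmas describe the low-entropy and high-entropy parts of an energy shell.

\begin{lemma}\label{L:typ}
Let $\Phi\in\DD$, and let $\om$ be an extreme point either of $\sS(\Phi)$ or of $\II$. Put $s=s(\om)$ and $E=E_\Phi(\om)$. For any $\gamma,\e>0$ there are a neighborhood $\OO\subset\II$ of $\om$ and projections $\Pi_J\in\aA_J$ such that, for all sufficiently large cubes $J$ and all $\psi\in\OO$,
$$
\rank\Pi_J\le e^{(s+\gamma)|J|},\qquad\psi(1-\Pi_J)\le\e,\qquad\psi\big((H_J/|J|-E)^2\big)\le\e.
$$
\end{lemma}
\begin{proof}
Choose an invertible density matrix $\rho$ on a cube of side $k$ such that $A=-k^{-d}\log\rho$ satisfies $\om(A)<s+\gamma/3$. For a large cube $\La$, let $A_\La$ be the sum of the translates of $A$ supported in $\La$. It is the mean of $k^d$ operators $-\log(\rho\otimes\dots\otimes\rho)$, each involving all but $o(|\La|)$ sites. By convexity of $K\mapsto\log\tr e^{-K}$, there are numbers $c_\La\to0$ such that, for any $t_0>0$, the operator
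$$
Y=c_\La+\frac1{t_0|\La|}\int_0^{t_0}e^{itH_\La}A_\La e^{-itH_\La}\dd t
$$
satisfies $\tr e^{-|\La|Y}\le1$. Put $Y'=H_\La/|\La|$. By Lemma \ref{L:dyn}, as $|\La|\to\infty$, the operators $Y$ and $Y'$ differ by $o(1)$ from the averages of $\tau_t\theta_xA$ and $\tau_t\theta_xh_\Phi$ over $[0,t_0]\times\La$.

Suppose that $\om$ is extreme in $\sS(\Phi)$. Translations are asymptotically abelian, so the only $\R\times\Z^d$-invariant vectors in the GNS space of $\om$ are the multiples of the cyclic vector \cite[Section 4.3]{BR}. Given $\e'>0$, the mean ergodic theorem then yields $t_0$ and arbitrarily large $\La$ such that
$$
\psi\big((Y-\om(A))^2\big)<\e',\qquad\psi\big((Y'-E)^2\big)<\e'
$$
for $\psi=\om$. If $\om$ is extreme in $\II$, the same holds with the time average omitted. Let $\OO$ be defined by these two inequalities.

Tile $J$, up to $o(|J|)$ sites, by translates of $\La$, and let $Y_J,Y'_J$ be the means of the corresponding translates of $Y,Y'$. They satisfy the same inequalities. Let $\Pi_J$ be the spectral projection of $Y_J$ for $(-\infty,s+2\gamma/3]$. The trace bound gives $\rank\Pi_J\le e^{(s+2\gamma/3+o(1))|J|}$, and $\psi(1-\Pi_J)\le9\e'/\gamma^2$. Finally, $\limsup_J\|Y'_J-H_J/|J|\|$ is small when $\La$ is large. It remains to take $\e'$ small and $\La$ large.
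\end{proof}

\begin{lemma}\label{L:flat}
Let $\om_*\in\II$ be such that $E=E_\Phi(\om_*)$ is interior to $E_\Phi(\II)$. Let $s'<s(\om_*)$, and let $\UU$ be a neighborhood of $\om_*$. There are $\kappa>0$, $L\ge1$ and invertible density matrices $\si_\pm$ on $\HH_{[1,L]^d}$ such that
$$
\|\si_\pm\|\le e^{-s'L^d},\qquad\bar\si_\pm\in\UU,\qquad\pm\big(E_\Phi(\bar\si_\pm)-E\big)>2\kappa.
$$
\end{lemma}
\begin{proof}
We may assume that $\UU$ is open. Mixing $\om_*$ slightly with states of extreme energy, we obtain $\psi_\pm\in\UU$ with $s(\psi_\pm)>s'$ and $\pm(E_\Phi(\psi_\pm)-E)>2\kappa$ for some $\kappa>0$. Let $\rho_\pm$ be their restrictions to $[1,k]^d$. For large $k$, the states $\bar\rho_\pm$ have the last two required properties. The entropy of $\rho_\pm$ exceeds $s'k^d$. By the law of large numbers for the logarithms of the eigenvalues, as $n\to\infty$ the matrix $\rho_\pm^{\otimes n^d}$ is at trace distance $o(1)$ from an invertible density matrix $\si_\pm$ of norm at most $e^{-s'(nk)^d}$. Then $\bar\si_\pm\to\bar\rho_\pm$, and we take $L=nk$ with $n$ large.
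\end{proof}

\section{Stationary states of generic interactions}

\subsection{Instability result}

Given an operator $B$ supported in a cube $I$, write $B_y=\theta_yB$. Our controls will be the interactions
\begin{equation}\label{E:Psi}
\Psi(I+y)=uN^{-d}(B_y+B_y^*),\qquad y\in\Z^d,
\end{equation}
with $\Psi(X)=0$ for all other $X$. Here $u>0$ is a small amplitude and $N$ is comparable to the side of $I$. The Lyapunov function will be $\psi\mapsto\psi(\VV)$, where $\VV=(B-B^*)/2i$. The operator $B$ is constructed from the following data.

\begin{condition}\label{C:d}
The numbers $s\ge0$, $E\in\R$, $\gamma,\kappa,\eta>0$, the interaction $\Phi$ and the set $\OO\subset\II$ are such that:
\begin{enumerate}
\item[(i)] $\Phi$ has finite range and $\de_\Phi\ne0$;
\item[(ii)] there are invertible density matrices $\si_\pm$ on $\HH_{[1,L]^d}$ with $\|\si_\pm\|\le e^{-(s+6\gamma)L^d}$ and $\pm(E_\Phi(\bar\si_\pm)-E)>2\kappa$;
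\item[(iii)] for all large cubes $J$ there are projections $\Pi_J\in\aA_J$ of rank at most $e^{(s+\gamma)|J|}$ such that, for all $\psi\in\OO$,
$$
\psi(1-\Pi_J)\le\eta^2,\qquad\psi\big((H_J/|J|-E)^2\big)\le\kappa^2\eta^2.
$$
\end{enumerate}
\end{condition}

Fix $b_0(\gamma)\in(0,1/100]$ with $((1+20b_0)^d-1)\log q\le\gamma$. For $0<b\le b_0(\gamma)$ and a large integer $\ell$, put
$$
N=\lceil b\ell\rceil,\quad r=\lceil\log^2\ell\rceil,\quad I=[1-r,\ell+N+r]^d,\quad\La^\circ=[2N,\ell-N]^d.
$$

\begin{proposition}\label{P:B}
Assume Condition \ref{C:d}, and let $0<b\le b_0(\gamma)$ and $T\ge1$. Along a sequence $\ell\to\infty$ there are operators $B\in\aA_I$ with the following properties, uniformly in $\psi\in\OO$ and in $y,A,t,J$.
\begin{enumerate}
\item[(a)] $\|B\|\le1+o(1)$ and $\|\de_\Phi B\|\le C_0/T+o(1)$, where $C_0$ is an absolute constant.
\item[(b)] There are numbers $c_\psi\in[1-3\eta^2,1]$ such that
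$$
\psi(B_y^*B)=c_\psi\prod_{i=1}^d(1-|y_i|/N)_++o(1),\qquad|y|\le8N.
$$
\item[(c)] $|\psi(BA)|\le(\eta+o(1))\|A\|$ for all $A\in\aA$. If $|y|>8N$ and $A$ is supported in a cube of side $2N$, then $|\psi(B_y^*AB)|\le(\eta+o(1))\|A\|$.
\item[(d)] Suppose in addition that $O=O^*\in\aA_\loc$ and $\zeta>0$ are given, with $|\bar\si_\pm(\tau_tO)|\le\zeta$ for $|t|\le2T$. Then $B$ can be chosen so that
$$
\Big\|N^{-d}\sum_{x\in J}\theta_x\tau_t(O)\,B\Big\|\le2\zeta+o(1)
$$
for $|t|\le T$ and all cubes $J\subset\La^\circ$ of side $N$.
\end{enumerate}
\end{proposition}

The proof occupies Subsection \ref{S:proof}. The products in (b) add up to $N^d$ when summed over $y$. Also, for large $\ell$, the interaction \eqref{E:Psi} satisfies
\begin{equation}\label{E:small}
\|\Psi\|\le2|I|uN^{-d}\|B\|\le4(2/b)^du.
\end{equation}

\begin{theorem}\label{T:inst}
Let $\Phi\in\DD$, and let $\om$ be an extreme point of $\sS(\Phi)$ which is not an equilibrium state. There is a neighborhood $\OO\subset\II$ of $\om$ with the following property. For any $\e>0$ there are an interaction $\Phi'$ with $\|\Phi'-\Phi\|\le\e$ and a local observable $\VV$ such that
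$$
\psi(\de_{\Phi'}\VV)>0\quad\text{for all }\psi\in\OO.
$$
In particular, $\sS(\Phi')\cap\OO=\varnothing$.
\end{theorem}
\begin{proof}
Put $s=s(\om)$ and $E=E_\Phi(\om)$. By \eqref{E:gap}, there is $\gamma>0$ with $s+6\gamma<S(E)$. Apply Lemma \ref{L:flat}, with $s'=s+6\gamma$, to a state of energy $E$ and entropy $S(E)$. This gives $\kappa$ and $\si_\pm$. Let $b=b_0(\gamma)$, and choose $\eta>0$ with
$$
3\eta^2+4(4/b)^d\eta\le1/4.
$$
Lemma \ref{L:typ}, with accuracy $\min(\eta^2,\kappa^2\eta^2/4)$, gives $\OO$ and $\Pi_J$. None of these objects depends on $\e$.

Condition \ref{C:d} holds for any finite-range $\Phi_1$ that is close enough to $\Phi$ and has $\de_{\Phi_1}\ne0$. The latter can be arranged by adding a small one-site term. Fix such a $\Phi_1$ with $\|\Phi_1-\Phi\|\le\e/2$. Choose $u>0$ with $4(2/b)^du\le\e/2$, and $T\ge\max(1,4C_0/u)$. Apply Proposition \ref{P:B} to $\Phi_1$, and put $\Phi'=\Phi_1+\Psi$. By \eqref{E:small}, $\|\Phi'-\Phi\|\le\e$. We have
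$$
\psi(\de_\Psi\VV)=uN^{-d}\,{\rm Re}\sum_y\psi\big(B_y^*B-BB_y^*+B_yB-BB_y\big),
$$
where the sum is over the at most $(4\ell)^d$ vectors $y$ such that $I+y$ meets $I$.

Let $\psi\in\OO$. By (b), the terms $B_y^*B$ with $|y|\le8N$ contribute $uc_\psi+o(1)$. By (c) and translation invariance, every other term has expectation at most $\eta+o(1)$ in modulus. By (a), $|\psi(\de_{\Phi_1}\VV)|\le u/4+o(1)$. Hence $\psi(\de_{\Phi'}\VV)\ge u/2-o(1)$, and it suffices to take $\ell$ large.
\end{proof}

\subsection{Ergodic hypothesis}

\begin{theorem}\label{T:erg}
There is a set $\GG\subset\DD$, residual in $\BB$, such that for $\Phi\in\GG$ every extreme point of $\sS(\Phi)$ is an equilibrium state. Thus a translation-invariant state is invariant under $\tau^\Phi$ if and only if it is a mixture of equilibrium states of $\Phi$ at inverse temperatures $\beta\in[-\infty,\infty]$.
\end{theorem}
\begin{proof}
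Fix a metric on $\II$. The map $\Phi\mapsto\sS(\Phi)$ has closed graph and $\II$ is compact. Therefore, for each $\psi\in\II$, the function $\Phi\mapsto\dist(\psi,\sS(\Phi))$ is lower semicontinuous, and its continuity points form a residual set. These functions are $1$-Lipschitz in $\psi$, and $\II$ is separable. Hence the set $\GG$ of points of $\DD$ at which all of them are continuous is residual.

If $\Phi\in\GG$ and $\om\in\sS(\Phi)$, then any neighborhood of $\om$ meets $\sS(\Phi')$ for all $\Phi'$ close enough to $\Phi$. By Theorem \ref{T:inst}, an extreme $\om$ must be an equilibrium state. The last assertion follows from Choquet's theorem and the stationarity of equilibrium states.
\end{proof}

\begin{remark}
The values $\beta=\pm\infty$ generically contribute only one state each. Indeed, the continuous concave functions $\Phi\mapsto\min_\II(\pm E_\Phi)$ are G\^ateaux differentiable on a residual set by Mazur's theorem, and there the minimizers are unique.
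\end{remark}

\subsection{Proof of Proposition \ref{P:B}}\label{S:proof}

The constants $c,C>0$ below may depend on all the data, but not on $\ell$. A quantity is \emph{negligible} if it is $O(\ell^{-k})$ for every $k$, and $\approx$ means equality up to an error of negligible norm. We use the Lieb--Robinson bound \cite{LR,BR} in the form
\begin{equation}\label{E:LR}
\big\|e^{itH_Y}Ae^{-itH_Y}-\tau_t(A)\big\|\le C|X|e^{-R}\|A\|
\end{equation}
for $A\in\aA_X$, $Y\supset X^R$ and $|t|\le3T$. The right-hand side is negligible when $R\ge r/2$, $\|A\|\le C$ and $|X|\le C\ell^d$. Put
$$
\La=[1,\ell]^d,\qquad\tilde\La=\La^{9N+r},\qquad M=\lfloor\ell^{d-1/4}\rfloor,\qquad t_\ell=\ell^{-d/2+1/10}.
$$
For large $\ell$, the choice of $b_0$ gives $\dim\HH_{\tilde\La\setminus\La}\le e^{\gamma\ell^d}$.

\medskip\textbf{Step 1. Target states.}
Let $\Delta$ be the change in energy when one cell of $\si_-^\infty$ is put in the state $\si_+$. Replace $L$ by a large multiple and $\si_\pm$ by the corresponding tensor powers. This does not change $\bar\si_\pm$, and it ensures that
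$$
\Delta=L^d\big(E_\Phi(\bar\si_+)-E_\Phi(\bar\si_-)\big)+O(L^{d-1})>0.
$$
Let $\ell$ run over the multiples of $L$. In a corner of $\La$, fix a cube $D$ of side $o(\ell)$, made of cells, and mark $M$ of its cells at distance at least $5r$ from each other and from $\Z^d\setminus D$.

For an integer $a\ge0$ and $p\in[0,1]$, consider the following product state on $\La$. The marked cells carry $(1-p)\si_-+p\si_+$. The first $a$ cells of $\La\setminus D$ in lexicographic order carry $\si_+$. All other cells carry $\si_-$. The mean of $H_\La$ is affine in $p$ with slope $M\Delta$. As $a$ increases, it passes from $\ell^d(E_\Phi(\bar\si_-)+o(1))$ to $\ell^d(E_\Phi(\bar\si_+)+o(1))$ in bounded steps. So for each integer $j$ with
\begin{equation}\label{E:j}
|j-E\ell^d|\le\kappa\ell^d+1
\end{equation}
we can choose $a$ so that the resulting density matrix $\si_{j,p}$ satisfies
\begin{equation}\label{E:mean}
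\tr(\si_{j,p}H_\La)=j+(p-\tfrac12)M\Delta+O(1).
\end{equation}
The variance of $H_\La$ in this state is $O(\ell^d)$. Fix a probability density $\varpi\in C_0^\infty(0,1)$ with $\varpi(1/2)=1$, and put
$$
\si_j=\int\si_{j,p}\,\varpi(p)\dd p,\qquad\text{so that}\quad\|\si_j\|\le\mu:=e^{-(s+6\gamma)\ell^d}.
$$

\medskip\textbf{Step 2. Initial subspace.}
For $j\in\Z$, let $Q_j$ be the spectral projection of $H_\La$ for $[j,j+1)$. Only $O(\ell^d)$ of these are nonzero. Let $\Pi=\Pi_{[1+r,\ell-r]^d}$, regarded as an element of $\aA_\La$. Let $P^0$ be the projection onto the span of the ranges of
$$
Q_je^{-itH_\La}\Pi,\qquad j\in\Z,\quad t\in\ell^{-d-1}\Z,\quad|t|\le T.
$$
It commutes with every $Q_j$, and $\rank P^0\le e^{(s+2\gamma)\ell^d}$ for large $\ell$. Put $P_j=P^0Q_j$ and $P=\sum_jP_j$. Here and below, sums over $j$ are restricted to \eqref{E:j}.

Let $|t|\le T$. By \eqref{E:LR} and $\|H_\La\|\le C\ell^d$, we have $\|(1-P^0)\tau_{-t}(\Pi)\|=o(1)$, and hence $\tau_t(1-P^0)\le1-\Pi+o(1)$. Moreover,
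$$
1-P\le1-P^0+\kappa^{-2}(H_\La/\ell^d-E)^2,\qquad\|\tau_t(H_\La)-H_\La\|\le C\ell^{d-1}.
$$
Condition \ref{C:d}(iii) now gives, for large $\ell$,
\begin{equation}\label{E:P}
\psi(\tau_tP)\ge1-3\eta^2,\qquad\psi\in\OO,\quad|t|\le T.
\end{equation}

\medskip\textbf{Step 3. Decay of overlaps.}
For $g=(t,x)\in\R\times\Z^d$, put $\alpha_g=\tau_t\theta_x$. Let $\Gamma$ be the group $\{g:\alpha_g={\rm id}\}$, and let $\varrho(g)=\min(1,\dist(g,\Gamma))$. Define
$$
D_\pm(g)=\sum_A\si_\pm^\infty\big((\alpha_{-g}A-A)^*(\alpha_{-g}A-A)\big),
$$
where $A$ runs over the matrix units at the site $(1,\dots,1)$. The states $\si_\pm^\infty$ are faithful and $\alpha_g$ commutes with translations, so $D_\pm$ vanishes exactly on $\Gamma$. It is continuous and $\Gamma$-periodic. Since $\de_\Phi\ne0$, we have $D_\pm(t,0)=c_\pm t^2+o(t^2)$ with $c_\pm>0$. If $|t|\le3T$ and $|x|\to\infty$, then $A$ and $\alpha_{-g}A$ become independent by \eqref{E:LR}, so $\liminf D_\pm(g)$ is at least the sum of the variances of the $A$'s, which is positive. Consequently $\Gamma$ has finitely many points with $|t|\le3T$, and
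\begin{equation}\label{E:D}
D_\pm(g)\ge c\varrho(g)^2,\qquad|t|\le2T.
\end{equation}

From now on, $|t|\le2T$ and $|x|\le9N$. Let $S_x$ be the cyclic shift by $x$ on $\HH_{\tilde\La}$, and let $U_g=e^{itH_{\tilde\La}}S_x$. Then $U_gAU_g^*\approx\alpha_g(A)$ for bounded $A\in\aA_\La$. Writing $\tr_\La$ for the partial trace over $\HH_\La$, we claim that
\begin{equation}\label{E:far}
\tr_\La(\si_jU_g)\approx0\quad\text{if }\varrho(g)\ge t_\ell.
\end{equation}

It suffices to prove this for $\si_{j,p}$, uniformly in $p$. Attach an auxiliary copy to each cell $i$ of $\La$, and let $\chi=\bigotimes_i\chi_i$ be a product purification of $\si_{j,p}$. Let $F_i$ be the projection onto $\chi_i$. For $\xi,\xi'\in\HH_{\tilde\La\setminus\La}$,
\begin{equation}\label{E:pur}
\langle\xi',\tr_\La(\si_{j,p}U_g)\xi\rangle=\langle\chi\otimes\xi',U_g(\chi\otimes\xi)\rangle.
\end{equation}
There is a cube of side at least $\ell/3$ in $\La\setminus D$ whose cells all carry the same state, $\si_+$ or $\si_-$. For a cell $i$, let $X_i$ be the union of the cells meeting $i^r\cup(i-x)^r$. Each $X_i$ meets at most $Cr^d$ others. We can therefore select $n\ge c(\ell/r)^d$ cells for which the sets $X_i$ are disjoint and lie in this cube.

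For a selected cell, let $\tilde\alpha$ be $\theta_{-x}$ followed by the evolution over time $-t$ with Hamiltonian $H_{(i-x)^r}$. It acts trivially on the auxiliary copies. The projection $\tilde F_i=\tilde\alpha(F_i)$ is supported in $X_i$ and its copy, and $\tilde F_i\approx U_g^*F_iU_g$. Since $\si_\pm$ is invertible, for each $A$ acting on the cell $i$ there is $A'$ acting on its copy with $A'\chi_i=A\chi_i$ and $\|A'\|\le C\|A\|$. Thus $(A-A')F_i=0$, and hence $(\tilde\alpha A-A')\tilde F_i=0$. It follows that
$$
\|(\tilde\alpha A-A)\chi\|=\|(\tilde\alpha A-A')(1-\tilde F_i)\chi\|\le C\|A\|\,\|(1-\tilde F_i)\chi\|.
$$
By \eqref{E:D} and \eqref{E:LR}, $\|\tilde F_i\chi\|^2\le1-ct_\ell^2$ for large $\ell$. Since $\prod F_i\chi=\chi$, the modulus of \eqref{E:pur} for unit vectors $\xi,\xi'$ is at most
$$
\Big\|\prod_iU_g^*F_iU_g\,(\chi\otimes\xi)\Big\|\approx\prod_i\|\tilde F_i\chi\|\le e^{-cnt_\ell^2}.
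$$
As $nt_\ell^2\ge c\ell^{1/5}r^{-d}$, this proves \eqref{E:far}.

\medskip\textbf{Step 4. Small times.}
We next show that
\begin{equation}\label{E:near}
\|\tr_\La(\si_jU_{(t,0)})\|\le C(1+M|t|)^{-2},\qquad|t|\le t_\ell.
\end{equation}
Let $\chi$ now be a product purification of $\si_{j,0}$. For each marked cell $i$, let $V_i$ be a unitary on this cell and its copy which takes $\chi_i$ to a purification of $\si_+$. Then $\si_{j,p}$ is obtained by applying each $V_i$ independently with probability $p$. Put
$$
W_i=e^{-itH_{i^r}}V_i^*e^{itH_{i^r}}V_i.
$$
We have $\|W_i-1\|\le C|t|$ and $\langle\chi,W_i\chi\rangle=1+it\Delta+O(t^2)$. By \eqref{E:LR},
$$
\langle\xi',\tr_\La(\si_{j,p}U_{(t,0)})\xi\rangle\approx e^{itpM\Delta}\big\langle\chi\otimes\xi',U_{(t,0)}(v(p)\otimes\xi)\big\rangle,
$$
where
$$
v(p)=\prod_i\big(e^{-itp\Delta}(1-p+pW_i)\big)\chi.
$$
The $W_i$ act on disjoint groups of cells. So $v(p)$ is the tensor product of a fixed unit vector and $M$ vectors $v_i(p)$, which satisfy
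$$
\tfrac12\le\|v_i\|\le1,\qquad\|v_i'\|\le C|t|,\qquad\|v_i''\|+|\langle v_i,v_i'\rangle|\le Ct^2.
$$
Split $v_i'$ into its components parallel and orthogonal to $v_i$. In the Leibniz expansion, terms with orthogonal components at different sets of indices are mutually orthogonal. Since $Mt^2\le1$, we obtain $\|v'\|\le C\sqrt M|t|\le C$ and $\|v''\|\le CMt^2\le C$. Multiplying by $\varpi(p)$ and integrating twice by parts in $p$ gives \eqref{E:near}.

\medskip\textbf{Step 5. A random embedding.}
Let $Z$ be a matrix on $\HH_\La$ with independent standard complex Gaussian entries, and put
$$
G=\sum_j\si_j^{1/2}ZP_j\in\aA_\La.
$$
For $K\in\aA_{\tilde\La}$ with $\|K\|\le1$, the expectation of $G^*KG$ is
$$
\mathbb E(K):=\sum_jP_j\otimes\tr_\La(\si_jK).
$$
Let $\xi,\xi'$ be unit vectors in the range of $P\otimes1$, a space of dimension at most $e^{(s+3\gamma)\ell^d}$. Regard $Z$ as a Gaussian vector. The linear map $Z\mapsto G\xi$ has operator norm at most $\mu^{1/2}$ and Hilbert--Schmidt norm $1$. Hence $\langle G\xi',KG\xi\rangle$ is a quadratic form in $Z$ whose matrix has operator norm at most $\mu$ and Hilbert--Schmidt norm at most $\mu^{1/2}$. By the Hanson--Wright inequality \cite{RV}, it deviates from its mean by more than $\lambda\le1$ with probability at most $C\exp(-c\lambda^2/\mu)$. For $\lambda=e^{-\gamma\ell^d}$, this bound is $C\exp(-ce^{(s+4\gamma)\ell^d})$.

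A $1/4$-net of the unit sphere has at most $\exp(Ce^{(s+3\gamma)\ell^d})$ points. A union bound therefore shows that, for any prescribed family of at most $e^{C\ell}$ contractions $K$, there is a realization of $G$ such that
\begin{equation}\label{E:conc}
G^*KG\approx\mathbb E(K)
\end{equation}
for all of them. We include $K=1$, the operators $U_g$ and $e^{itH_\La}$, and the projections listed in Step 7, which do not depend on $G$. These form polynomially many curves in $t$ with polynomial Lipschitz constants. So a grid of mesh $e^{-\ell}$ gives \eqref{E:conc} for all the times concerned. In particular, $\|G\|\le2$.

Since $G^*\alpha_g(G)\approx\mathbb E(U_g)U_g^*$, estimates \eqref{E:far} and \eqref{E:near} give
\begin{align}
G^*\alpha_g(G)&\approx0&&\text{if }\varrho(g)\ge t_\ell,\label{E:G1}\\
\|G^*\tau_t(G)\|&\le C(1+M|t|)^{-2}&&\text{if }|t|\le t_\ell.\label{E:G2}
\end{align}
Now let $t=t'/M$ with $t'$ bounded. The terms of $\Phi$ crossing the boundary of $\La$ have total norm $O(\ell^{d-1})=o(M)$. Thus
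$$
G^*\tau_t(G)=G^*e^{itH_\La}Ge^{-itH_\La}+o(1)=\sum_j\tr\big(\si_je^{it(H_\La-j)}\big)P_j+o(1).
$$
By \eqref{E:mean}, the variance bound and $\ell^{d/2}=o(M)$, this equals
$$
P\int\varpi(p)e^{it'\Delta(p-1/2)}\dd p+o(1).
$$
Combining this with \eqref{E:G2} and Fourier inversion, we obtain
\begin{equation}\label{E:G3}
\frac{M\Delta}{2\pi}\int_{|t|\le t_\ell}G^*\tau_t(G)\dd t=P+o(1).
\end{equation}

\medskip\textbf{Step 6. Definition of $B$, and properties (a), (b).}
For a real function $f\in C_0^\infty(-T,T)$, put
$$
B[f]=\Big(\frac{M\Delta}{2\pi N^d}\Big)^{1/2}\sum_{x\in[0,N)^d}\int f(t)\,e^{itH_I}\theta_x(G)e^{-itH_I}\dd t\ \in\aA_I.
$$
Up to a negligible error, the integrand is $f(t)\alpha_{(t,x)}(G)$. Let $|y|\le8N$. In the product $\theta_y(B[f])^*B[f]$, write
$$
\alpha_g(G)^*\alpha_{g'}(G)=\alpha_g\big(G^*\alpha_{g'-g}(G)\big).
$$
By \eqref{E:G1}, only the pairs with $g'-g=(t_0+t'',x_0)$, where $(t_0,x_0)\in\Gamma$ and $|t''|\le t_\ell$, contribute. For these, $\alpha_{g'-g}=\tau_{t''}$. Only finitely many points of $\Gamma$ occur, and a shift by $x_0$ affects $O(N^{d-1})$ values of $x$. So \eqref{E:G2} and \eqref{E:G3} give
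\begin{equation}\label{E:gram}
\theta_y(B[f])^*B[f]=N^{-d}\sum_x\int f(t)f^\Gamma(t)\,\alpha_{(t,x)}(P)\dd t+o(1),
\end{equation}
where $x$ runs over $[0,N)^d\cap(y+[0,N)^d)$ and $f^\Gamma(t)=\sum_{(t_0,x_0)\in\Gamma}f(t+t_0)$. In particular,
\begin{equation}\label{E:Bn}
\|B[f]\|^2\le\int|f|\,|f|^\Gamma\dd t+o(1).
\end{equation}

Fix a nonnegative $f_0\in C_0^\infty(-1,1)$ equal to $1$ on $[-1/2,1/2]$. Take $f(t)=c_1f_0(t/T)$, with $c_1>0$ chosen so that $\int ff^\Gamma=1$, and put $B=B[f]$. Then $\|B\|\le1+o(1)$. Property (b) follows from \eqref{E:gram} and \eqref{E:P}, with $c_\psi=\int ff^\Gamma\psi(\tau_tP)\dd t$.

Let $\nu(R)$ be the number of points of $\Gamma$ with $|t_0|\le R$. Since $\Gamma$ is a group, covering $[-2T,2T]$ by eight intervals of length $T/2$ gives $\nu(2T)\le8\nu(T/2)$. Also $1=\int ff^\Gamma\ge c_1^2\nu(T/2)T/2$. Therefore
$$
\int|f'|\,|f'|^\Gamma\dd t\le c_1^2\,\nu(2T)\,T^{-1}\|f_0'\|_{L^2}^2\le16\,T^{-2}\|f_0'\|_{L^2}^2.
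$$
By \eqref{E:LR} and integration by parts, $\de_\Phi B\approx i[H_I,B]=-B[f']$. Thus \eqref{E:Bn} gives (a), with $C_0=4\|f_0'\|_{L^2}$.

\medskip\textbf{Step 7. Properties (c), (d).}
Let $J\subset\La^\circ$ be a cube of side $N$, and let $K\in\aA_{J^r}$ be a projection. For $g=(t,x)$ with $|t|\le T$ and $x\in[0,N)^d$, put
$$
J'=(J-x)^{2r}\subset\La,\qquad K_g=e^{-itH_{J'}}\theta_{-x}(K)e^{itH_{J'}}\approx\alpha_{-g}(K).
$$
If the projections $K_g$ are included in Step 5, then $\|K\alpha_g(G)\|^2\approx\|\mathbb E(K_g)\|$. The coefficients in the definition of $B$ grow at most polynomially in $\ell$. Hence
\begin{equation}\label{E:K}
\sup_{j,p,g}\tr(\si_{j,p}K_g)\approx0\quad\Longrightarrow\quad KB\approx0.
\end{equation}

First take $K=\Pi_J$. The rank of $K_g$ on $\HH_{J'}$ is at most $e^{(s+\gamma+o(1))N^d}$, while the restriction of $\si_{j,p}$ to $J'$ has norm at most $e^{-(s+6\gamma-o(1))N^d}$. By \eqref{E:K}, $B\approx(1-\Pi_J)B$. The first part of (c) now follows from the Cauchy--Schwarz inequality and Condition \ref{C:d}(iii).

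If $|y|>8N$, then $\La^\circ\setminus(I+y)$ contains a slab of $\La^\circ$ of width $5N$. So we can choose $J$ disjoint from both $I+y$ and the support of $A$. Then $B_y^*AB\approx(1-\Pi_J)B_y^*AB$ for $\|A\|\le1$, which gives the second part of (c).

For (d), by continuity in time it suffices to treat the operators
$$
\bar O=N^{-d}\sum_{z\in J}\theta_z\tau_{t_1}(O),\qquad t_1\in\ell^{-1}\Z,\quad|t_1|\le T.
$$
With negligible error, we may regard $\bar O$ as a self-adjoint element of $\aA_{J^r}$. Let $K$ be its spectral projection for $\R\setminus[-2\zeta,2\zeta]$. Then $K_g$ is the corresponding spectral projection of an operator $\bar O_g\approx\alpha_{-g}(\bar O)$. Up to a negligible error, $\bar O_g$ is the mean of $N^d$ bounded terms, each supported within distance $r$ of its own site.

All but $o(N^d)$ of these terms meet only $\si_+$-cells or only $\si_-$-cells. So the expectation of $\bar O_g$ in $\si_{j,p}$ is, up to $o(1)$, a convex combination of the numbers $\bar\si_\pm(\tau_{t_1-t}O)$, and has modulus at most $\zeta+o(1)$. Its centered moment of order $2k$ is at most $C_k(r/N)^{dk}$, because a product of centered terms has zero expectation when one of them shares no cell with the others. By Markov's inequality, $\tr(\si_{j,p}K_g)$ is negligible. Thus $KB\approx0$ and $\|\bar OB\|\le2\zeta+o(1)$. The proposition is proved. \qed

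\section{Applications}

\subsection{Time averages and eigenvectors}

Let $H_n$ be the Hamiltonian on the torus $(\Z/n\Z)^d$ obtained by periodizing the terms $\Phi(X)$ with $\diam X<n/2$.

\begin{corollary}\label{C:eig}
For $\Phi\in\GG$, the following states are mixtures of equilibrium states.
\begin{enumerate}
\item[(i)] Any limit point, as $T,n\to\infty$, of the averages of $\om_0\circ\tau_t\theta_x$ over $[0,T]\times[1,n]^d$, where $\om_0$ is an arbitrary state on $\aA$.
\item[(ii)] Any local limit point of the translation averages of density matrices $\rho_n$ commuting with $H_n$. In particular, $\rho_n$ may be the projection onto any eigenvector of $H_n$.
\end{enumerate}
\end{corollary}
\begin{proof}
The limits in (i) are invariant under $\R\times\Z^d$. In (ii), the averaged states vanish on $i[H_n,A]$. For local $A$, this operator is approximated by $i[H_{[-R,R]^d},A]$ as $R\to\infty$, uniformly in $n>4R$, by \eqref{E:norm}. In both cases the limit belongs to $\sS(\Phi)$, and Theorem \ref{T:erg} applies.
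\end{proof}

\subsection{Approach to equilibrium}

\subsubsection{Convergence along a subsequence}

Corollary \ref{C:eig} allows several temperatures in the limit. For a fixed ergodic initial state $\om_0$, we can reach a single one. Put
$$
\om_T^\Phi=\frac1T\int_0^T\om_0\circ\tau_t^\Phi\dd t.
$$

\begin{theorem}\label{T:app}
Let $\om_0\in\II$ be ergodic. For all $\Phi$ in a residual subset of $\DD$, there is a sequence $T_n\to\infty$ such that $\om_{T_n}^\Phi$ converges to an equilibrium state $\om_\infty$ with $E_\Phi(\om_\infty)=E_\Phi(\om_0)$. If $\om_0$ is not itself an equilibrium state, then
$$
s(\om_\infty)=S(E_\Phi(\om_0))>s(\om_0).
$$
\end{theorem}

Every translation-invariant product state, pure or mixed, is admissible. One residual set serves for any countable family of initial states.

\subsubsection{Proof of Theorem \ref{T:app}}

For $n\ge1$ and $O=O^*\in\aA$, the function
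$$
m_{n,O}(\Phi)=\inf_{T\ge n}\om_T^\Phi(O)
$$
is upper semicontinuous on $\DD$ by Lemma \ref{L:dyn}, and is $1$-Lipschitz in $O$. So the common continuity points of all these functions form a residual set. Let $\Phi$ be such a point. Let $\KK\subset\II$ be the compact set of limit points of $\om_T^\Phi$ as $T\to\infty$. All its elements have energy $E=E_\Phi(\om_0)$.

If $\om_0$ is an equilibrium state, it is stationary and there is nothing to prove. Otherwise \eqref{E:gap} holds. Put $s=s(\om_0)$ and fix $\gamma>0$ with $s+6\gamma<S(E)$. Let $\beta$ be the slope of a supporting line of $S$ at $E$, and let $\om_*\in\EE_\beta$ have energy $E$.

\medskip\textbf{Step 1. The Lyapunov function.}
For a small constant $c>0$, the free energy
$$
F(\psi)=c\big(S(E)-s(\psi)+\beta(E_\Phi(\psi)-E)\big)
$$
takes values in $[0,1]$. It is affine and lower semicontinuous, and vanishes exactly on $\EE_\beta$. We have to show that $\min_\KK F=0$. Suppose instead that $\min_\KK F>a>0$.

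A lower semicontinuous affine function on $\II$ is the supremum of an upward directed family of strictly smaller continuous affine functions, and these are uniform limits of functions $\psi\mapsto\psi(O)$ \cite[Section I.1]{Al}. By compactness, for any $\zeta>0$ there is $O=O^*\in\aA_\loc$ with
\begin{equation}\label{E:O}
-\zeta<\psi(O)<F(\psi)\ \text{ on }\II,\qquad\psi(O)>a\ \text{ on }\KK.
\end{equation}
We take $\zeta$ to be a small multiple of $a^3$, and then $b\le b_0(\gamma)$ so small that $b(1+\|O\|)\le\zeta$. Put
$$
m=\min_{\psi\in\KK}\psi(O)=\lim_{n\to\infty}m_{n,O}(\Phi)>a.
$$
We shall lower this minimum by a fixed amount, using arbitrarily small controls.

\medskip\textbf{Step 2. The effect of the control.}
Let $\vartheta,\eta\in(0,1)$ be small. Let $T_0\ge1$ satisfy $\om_{T_0}^\Phi(O)>a$, and put $u=\vartheta/T_0$ and $T=T_0/\vartheta^2$. Since $\om_*$ is stationary and $|\om_*(O)|<\zeta$, the set
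$$
\UU=\Big\{\psi\in\II:\ \max_{|t|\le2T}|\psi(\tau_t^\Phi O)|<\zeta\Big\}
$$
is an open neighborhood of $\om_*$. Apply Lemma \ref{L:flat} with this $\UU$ and $s'=s+6\gamma$, and then Lemma \ref{L:typ} to $\om_0$. For a finite-range $\Phi_1$ close enough to $\Phi$, with $\de_{\Phi_1}\ne0$, Condition \ref{C:d} holds with $\OO=\{\om_0\}$. By Lemma \ref{L:dyn}, so does the hypothesis of Proposition \ref{P:B}(d), and $\om_{T_0}^{\Phi_1}(O)>a$. Define $\Psi$ by \eqref{E:Psi}, and put $\Phi'=\Phi_1+\Psi$. Write $\tau,\tau'$ for the dynamics of $\Phi_1,\Phi'$.

Fix $t\in[0,T_0]$ and a cube $J$ of side $N$, and put
$$
h(t)=\om_0(\tau_tO),\qquad A=N^{-d}\sum_{x\in J}\theta_x\tau_t(O)-h(t).
$$
By ergodicity, $\om_0(A^2)\to0$ as $\ell\to\infty$, uniformly in $t$. By translation invariance,
$$
\om_0(\tau'_tO)-h(t)=\om_0(\tau'_t\tau_{-t}A).
$$
Expand $\tau'_t\tau_{-t}$ by Duhamel's formula to second order. The generator at time $t'$ is $\tau_{t'}\de_\Psi\tau_{-t'}$, which is $\de_\Psi$ with $B$ replaced by $\tau_{t'}B$. By \eqref{E:LR}, up to negligible errors, $A$ is supported in $J^r$ and each of the first three commutators involves $O(\ell^d)$ translates of $B$. So each has norm at most $C_1u$ on the operators to which it is applied. Here and below, $C_1$ depends only on $b$, $O$ and $d$. By (a), $\|\tau_{t'}B-B\|\le C_0\vartheta^2+o(1)$ for $0\le t'\le T_0$. Hence
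$$
\Big\|\tau'_t\tau_{-t}A-A-t\de_\Psi A-\frac{t^2}2\de_\Psi^2A\Big\|\le C_1\vartheta^3+o(1).
$$

Now apply $\om_0$ and expand the commutators, with all indices restricted to one cube of side $O(\ell)$ containing those that contribute. A product which begins or ends with $A$ has expectation $o(1)$. By (c), a product which begins with some $B_y$, or ends with some $B_y^*$, has expectation at most $C_1\eta+o(1)$ in modulus. What remains is
\begin{equation}\label{E:sec}
\om_0(\tau'_tO)\le h(t)+u^2t^2N^{-2d}\sum_{y,z}\om_0(B_y^*AB_z)+C_1(\vartheta^3+\eta)+o(1).
\end{equation}
By (c), the pairs with $|y-z|>8N$ can be absorbed in the error. So can the pairs for which $I+z$ misses $J^r$, since then $A$ can be moved to the right end. Two kinds of pairs are left.

If $J\subset\La^\circ+z$, then (d) gives $\|AB_z+h(t)B_z\|\le2\zeta+o(1)$. By (b),
$$
N^{-d}\sum_{|y-z|\le8N}\om_0(B_y^*AB_z)=-c_{\om_0}h(t)+O(\zeta)+o(1).
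$$
There are $\ell^d(1+O(b))$ such $z$. For each of the remaining $O(b\ell^d)$ values of $z$, the same sum is $O(1+\|O\|)$. These implied constants depend only on $d$. Since $|h|\le1$ by \eqref{E:O}, inequality \eqref{E:sec} becomes
\begin{equation}\label{E:dec}
\om_0(\tau'_tO)\le h(t)-u^2t^2b^{-d}\big(h(t)-C_d\zeta\big)+C_1(\vartheta^3+\eta)+o(1).
\end{equation}

\medskip\textbf{Step 3. Conclusion.}
The function $h$ takes values in $[-\zeta,1]$, and its mean over $[0,T_0]$ exceeds $a$. Hence
$$
\int_0^{T_0}t^2h(t)\dd t\ge\int_0^{aT_0}t^2\dd t-\zeta\int_0^{T_0}t^2\dd t=\frac{a^3-\zeta}3\,T_0^3.
$$
Choose $\zeta$ in Step 1 so that $(1+C_d)\zeta\le a^3/2$. Averaging \eqref{E:dec} gives
$$
\om_{T_0}^{\Phi'}(O)\le\om_{T_0}^{\Phi_1}(O)-\tfrac16a^3b^{-d}\vartheta^2+C_1(\vartheta^3+\eta)+o(1).
$$
Fix $\vartheta$ small and $\eta=\vartheta^3$. Then there is $\e_0>0$, independent of $T_0$ and $\Phi_1$, such that for large $\ell$
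$$
\om_{T_0}^{\Phi'}(O)\le\om_{T_0}^{\Phi_1}(O)-3\e_0.
$$

Fix $n$ with $m_{n,O}(\Phi)>m-\e_0$. There are arbitrarily large $T_0\ge n$ with $a<\om_{T_0}^\Phi(O)<m+\e_0$, and these inequalities persist for $\Phi_1$ close to $\Phi$. Thus
$$
m_{n,O}(\Phi')<m-2\e_0<m_{n,O}(\Phi)-\e_0.
$$
By \eqref{E:small}, $\|\Phi'-\Phi\|\le\|\Phi_1-\Phi\|+4(2/b)^d\vartheta/T_0$, which can be made arbitrarily small. This contradicts the continuity of $m_{n,O}$ at $\Phi$. Hence $\KK$ contains a state $\om_\infty\in\EE_\beta$. Its energy is $E$, so its entropy is $S(E)$. \qed

\end{document}
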